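\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jm}{\langle m\rangle}
\DeclareMathOperator{\dive}{div}

\title{Deforming a sound-hard obstacle without changing
a single far-field measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $N\geq3$ we construct a sound-hard Lipschitz obstacle,
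homeomorphic to a ball, which can be continuously enlarged while its
far-field pattern for one given incident plane wave stays the same. Hence
even local uniqueness fails. For every $N\geq2$ we also obtain two different
smooth sound-hard obstacles with the same pattern.
\end{abstract}

{\footnotesize\hfill\begin{tabular}{l}
Tre specchi prenderai; e i due rimovi\\
da te d'un modo, e l'altro, pi\`u rimosso,\\
tr'ambo li primi li occhi tuoi ritrovi.\\ \\
Dante, Paradiso, C.II, 97--99.
\end{tabular}}

\section{Introduction}

This paper is concerned with the scattering of acoustic waves by a sound-hard
\emph{obstacle} $D\subset\R^N$, $N\geq2$. By an obstacle we mean the closure
of a bounded Lipschitz open set such that $G=\R^N\backslash D$ is connected.
Given $k>0$ and $\omega\in\mathbb{S}^{N-1}$, the total field is the unique
weak solution of
\begin{equation}\label{dirpbm}
\left\{\begin{array}{ll}
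\Delta u+k^2u=0 & \text{in }G,\\
u(X)=u^s(X)+\rme^{\rmi k\omega\cdot X} & X\in G,\\
\partial_\nu u=0 & \text{on }\partial G,\\
\lim_{r\to\infty}r^{(N-1)/2}(\partial_ru^s-\rmi ku^s)=0 & r=|X|.
\end{array}\right.
\end{equation}
Its \emph{far-field pattern} $u_\infty$ is defined by
$u^s(X)=\rme^{\rmi kr}r^{-(N-1)/2}\{u_\infty(X/r)+O(1/r)\}$.

The patterns for all directions $\omega$ determine $D$ \cite{KK}. It is a
long-standing question whether one direction and one wavenumber suffice, at
least among obstacles close to a given one; see \cite[Chapter~5]{CK} for the
background and \cite{DLT,LLO} for recent accounts of single measurement
problems. We show that the answer is negative. For $N\geq3$ a continuous
family of obstacles may share one pattern, Theorem~\ref{mainthm}. For
$N\geq2$ global uniqueness fails also among smooth obstacles,
Theorem~\ref{pairthm}.

Let us recall what is known. In the sound-soft case, D.~Colton and
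B.~Sleeman \cite{CS} obtained uniqueness for small obstacles, and P.~Stefanov
and G.~Uhlmann \cite{SU} obtained local uniqueness near any smooth obstacle.
Both arguments rest on a lower bound for the first Dirichlet eigenvalue of
the region between two obstacles. Such a bound rules out any sound-soft
analogue of Theorem~\ref{mainthm}.

For polyhedra the boundary condition makes little difference. After work of
J.~Cheng and M.~Yamamoto \cite{CY}, G.~Alessandrini and L.~Rondi \cite{AR}
showed that one pattern determines a sound-soft polyhedral scatterer. Their
method was carried over to the sound-hard case by H.~Liu and J.~Zou
\cite{LZ}, with $N$ waves, and by J.~Elschner and M.~Yamamoto \cite{EY}, with
one wave for solid polyhedra; for stability see \cite{LPRX}. Two kinds of
sound-hard non-uniqueness are classical. A flat screen parallel to $\omega$
does not scatter, and suitable concentric balls scatter a suitable spherical
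wave in the same way. In the first case the scatterer is not a solid, and in
the second the incident wave is not plane.

Our starting point is the reflection argument of \cite{AR}. If two obstacles
have the same pattern, then the boundary condition holds on a surface inside
the exterior of one of them. A flat surface of this kind acts as a mirror:
the solution is symmetric between the boundary and the image of the boundary,
this image is a further mirror, and the chain of mirrors runs to infinity,
which is impossible. We use the first link of this chain in the opposite
direction, as a means of construction. In a closed cavity a finite chain of
mirrors does exist. We open the cavity by a thin slit, and we keep one
interior mirror by bending it together with the walls.

At first sight this is an ill-posed task, because a wall acts on a distant
mirror through an infinitely smoothing operator. It becomes a Fredholm
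problem when we take as unknown a conformal map of the region between the
wall and its image, that is, when the reflection itself is the unknown.
Reflection across analytic curves goes back to Schwarz, and to H.~Lewy
\cite{Lewy} for equations with lower order terms. We need it only in the form
of a weighted estimate, Lemma~\ref{reflem}. Conformal parametrization is a
standard device for free boundaries, and the thin slit limit is of the type
studied by J.~T.~Beale \cite{Beale}.

In Section~\ref{thmsec} we state the results and deduce them from the
existence of a \emph{hidden cell}, Theorem~\ref{cellthm}. In
Section~\ref{mirrorsec} we study the closed cavity and its \emph{three
mirrors}, the main step being Proposition~\ref{ontoprop}. In
Section~\ref{slitsec} we open the slit and prove Theorem~\ref{cellthm}.

\section{The non-uniqueness results}\label{thmsec}

\begin{teo}\label{mainthm}
Let $N\geq3$, $k>0$ and $\omega\in\mathbb{S}^{N-1}$. There are sound-hard
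obstacles $D_\vartheta$, $0<\vartheta<\pi$, all with the same far-field
pattern, such that
\begin{enumerate}
\item[(i)] each $D_\vartheta$ is homeomorphic to a closed ball, and its
volume is strictly increasing in $\vartheta$;
\item[(ii)] the sets $D_\vartheta$ form one orbit of the flow of a compactly
supported $C^\infty$ vector field on $\R^N$.
\end{enumerate}
\end{teo}

In particular, the domain derivative of the far-field pattern, see
\cite{Het}, vanishes on a vector field which is not tangent to the boundary.

\begin{teo}\label{pairthm}
Let $N\geq2$, $k>0$ and $\omega\in\mathbb{S}^{N-1}$. There are sound-hard
obstacles $D\subsetneq D'$ with the same far-field pattern. They can be
chosen homeomorphic to a closed ball. Alternatively, they can be chosen with
$C^\infty$ boundary and two connected components each.
\end{teo}

Our connected obstacles have edges. We do not decide the question for
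obstacles which are both smooth and connected, nor that of local uniqueness
near a smooth obstacle.

After a dilation and a rotation we may take $k=1$ and $\omega=e_N$. Write
$X=(X',X_N)$. For $N\geq3$, a set or a function is called \emph{symmetric} if
it is invariant under all orthogonal transformations of $X'$, and the
\emph{section} of a symmetric set is its image in the half-plane of the
variables $(|X'|,X_N)$. For $N=2$ no symmetry is required, and a set is its
own section.

\begin{defin}
A \emph{hidden cell} of $D$ is a nonempty bounded Lipschitz open set
$\Omega\subset G$ such that the solution of \eqref{dirpbm} belongs to
$C^1(\overline\Omega)$ and $\partial_\nu u=0$ almost everywhere on
$\partial\Omega$.
\end{defin}

\begin{teo}\label{cellthm}
For every $N\geq2$ there is a symmetric obstacle $D$ with a symmetric hidden
cell $\Omega$, of each of the following two types.
\begin{enumerate}
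\item[(I)] The section of $D$ is a rectangle, with its left side on the axis
if $N\geq3$, from which an interior chamber and a horizontal slit have been
removed. The chamber is bounded by two horizontal segments and by two smooth
graphs over the vertical variable, which meet the segments orthogonally. The
slit joins a flat part of the right wall to the exterior. The section of
$\Omega$ is the part of the chamber to the left of a third such graph, lying
strictly between the two walls.
\item[(II)] The section of $D$ consists of two disjoint closed smooth Jordan
domains. The section of $\Omega$ is the ring between the first of them and a
larger smooth Jordan domain, whose closure does not meet the second.
\end{enumerate}
\end{teo}

The next two sections are devoted to this statement. Let us see how the other
two follow from it.

\begin{proof}[Proof of Theorems~\ref{mainthm} and~\ref{pairthm}]
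If $\Omega$ is a hidden cell, then
$\int_\Omega(\nabla u\cdot\nabla\psi-u\psi)=0$ for all
$\psi\in C_c^\infty(\R^N)$. Subtract this from the weak formulation of
\eqref{dirpbm}. We find that, whenever $D\cup\overline\Omega$ is an obstacle,
its total field is the restriction of $u$, so its far-field pattern is that
of $D$. Taking $D'=D\cup\overline\Omega$ in (I) and in (II) gives
Theorem~\ref{pairthm}.

Let now $N\geq3$, take $D$ and $\Omega$ of type (I), and set
\[
\Omega_\vartheta=\{X\in\Omega:\ X_1>|X'|\cos\vartheta\},\qquad
D_\vartheta=D\cup\overline{\Omega_\vartheta}.
\]
By uniqueness for \eqref{dirpbm}, $u$ is symmetric. Hence $\nabla u$ is
tangent to the hypersurface $X_1=|X'|\cos\vartheta$, and $\Omega_\vartheta$
is a hidden cell too.

The exterior of $D_\vartheta$ is connected. Near each point of the new face,
in suitable smooth coordinates $\xi$, the set $D_\vartheta$ is obtained from
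some of the half-spaces $\{\xi_i\leq0\}$ by unions and intersections. It is
therefore a Lipschitz subgraph in the direction $(1,\ldots,1)$. Thus
$D_\vartheta$ is an obstacle, with the same pattern as $D$.

Both $D$ and $\overline{\Omega_\vartheta}$ are topological balls. They meet
along the product of a spherical cap with three sides of the section of
$\Omega$, which is a locally flat $(N-1)$-disc in both boundaries. This gives
(i).

For (ii), take the gradient of the first coordinate on $\mathbb{S}^{N-2}$,
let it act on $X'/|X'|$, and multiply it by a symmetric cutoff function equal
to $1$ near $\overline\Omega$ and to $0$ near the axis. Its flow preserves
$D$ and $\Omega$, and moves the cap through all apertures
$\vartheta\in(0,\pi)$.
\end{proof}

\section{The \emph{three mirrors}}\label{mirrorsec}

We describe the section by a holomorphic function $Z=Z(x+\rmi y)$. If $N=2$,
then $Z$ is the point $X$ itself. If $N\geq3$ we put $|X'|=\eta^{-1}+\Re Z$
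and $X_N=\Im Z$, with $\eta>0$ small. For symmetric functions the Helmholtz
equation becomes
\begin{equation}\label{eq}
\dive(\rho\nabla u)+\rho qu=0,\qquad q=|Z'|^2,\quad
\rho=(1+\eta\,\Re Z)^{N-2},
\end{equation}
and the homogeneous Neumann condition keeps its form. Equation \eqref{eq}
also makes sense for $\eta=0$. For this value we fix a solution $u_0$ and
three lines $x=x_j$, the mirrors, such that
\[
\partial_xu_0(x_j,\cdot)=0,\qquad x_1=-a<x_2=0<a<x_3 .
\]
The line $x=a$ is the image of the first mirror in the second.

\medskip\noindent
\emph{Model I.} Here $Z=\sqrt5\,(x+\rmi y)$, $0\leq y\leq\pi$, $q=5$,
$a=\pi$, $x_3$ is a large multiple of $2\pi$, and
\[
u_0=\cos2x\cos y+\rmi\cos x\cos2y .
\]
Functions of $y$ are extended to be even and $2\pi$-periodic, which encodes
the Neumann condition on $y=0,\pi$. They are expanded in the modes
$e_m=\cos my$, $m\geq0$.

\medskip\noindent
\emph{Model II.} Write $J_n'+\rmi Y_n'=\mu_n\rme^{\rmi\theta_n}$ for the
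modulus and phase of the derivatives of the Bessel functions
\cite[\S10.18]{DLMF}. We have $\theta_1(0+)=\pi/2$, and $\theta_1$ decreases
on $(0,1)$ and increases to infinity, with positive derivative, on
$(1,\infty)$. Hence the equations
\[
\theta_1(r_2)=\theta_1(r_1)+\pi,\qquad \theta_1(r_3)=\theta_1(r_1)+3\pi
\]
define $r_2,r_3>1$ as analytic functions of $r_1\in(0,\infty)$. The function
$\cC=J_1\sin\theta_1(r_1)-Y_1\cos\theta_1(r_1)$ satisfies $\cC'(r_j)=0$, and
so $\cC_j=\cC(r_j)\neq0$. As $r_1\to\infty$ we have $r_2-r_1\to\pi$ and
$r_3-r_1\to3\pi$. We take $r_1>1$ so large that $r_1r_3>r_2^2$, and set
\[
Z=r_2\rme^{x+\rmi y},\quad q=r_2^2\rme^{2x},\quad x_j=\log(r_j/r_2),\quad
u_0=\cC(r_2\rme^x)\rme^{\rmi y}.
\]
Functions of $y$ are $2\pi$-periodic, with modes $e_m=\rme^{\rmi my}$,
$m\in\mathbb{Z}$.

\medskip
The values of $x_3$ in Model I and of $r_1$ in Model II are chosen in
Proposition~\ref{ontoprop}, independently of the constants introduced below.
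With $\jm=1+|m|$, let $Y^s_\tau$ be the space of functions $g=\sum g_me_m$
with finite norm $\sum\jm^s\rme^{\tau|m|}|g_m|$.

We begin with the region near the third mirror. Fix $a<c'<c<x_3<L$ such that
\begin{equation}\label{thin}
(L-c')^2\max_{[c',L]}q<1 .
\end{equation}
Fix also a narrow strip $S$ around $x=c$. By the interior analytic estimates
for elliptic equations, there is $0<\sigma<\min\{1,x_3-c\}$ such that all
solutions of \eqref{eq} in $S$ satisfy
\begin{equation}\label{analytic}
\|u(c,\cdot)\|_{Y^2_{2\sigma}}\leq C\|u\|_{L^2(S)},
\end{equation}
uniformly for small, even complex, $\eta$.

Let $\cP$ be a finite dimensional space of real functions in
$C_c^\infty(2,3)$, to be chosen later. For small $p\in\cP$ let
$Q_p=\{c'<x<x_3+p(y)\}$. Consider \eqref{eq} in $Q_p$ with Dirichlet datum
$g$ on $x=c'$ and the homogeneous Neumann condition elsewhere. By
\eqref{thin} this problem is coercive for small $p$ and $\eta$. Let $\cK g$
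be the trace of its solution on $x=c$. Let $\mathcal{G}$ be its Green
function, and let $b$ be the trace on $x=c$ of $\mathcal{G}(\cdot,P)$, where
$P=(x_3,y_0)$ and $y_0$ is close to $1$.

Pull $Q_p$ back to $Q_0$ by $(x,y)\mapsto(x+\chi_1(x)p(y),y)$, with
$\chi_1=1$ near $x_3$ and $\chi_1=0$ on $S$ and to its left. The coefficients
become holomorphic in $(p,\eta)$. By \eqref{analytic},
$\cK:Y^2_\sigma\to Y^2_{2\sigma}$ and $b\in Y^2_{2\sigma}$ are locally
bounded, hence holomorphic, functions of $(p,\eta)$. Moreover $b$ is
continuous in $y_0$.

For $p=0$, $\eta=0$ we write $\cK_0$ for $\cK$. We let $Eg$ be the trace on
$x=c$ of the solution in $Q_0$ with $u=0$ on $x=c'$ and $u_x=g$ on $x=x_3$.
Both operators are Fourier multipliers. The multiplier of $E$ is
$O(\rme^{-(x_3-c)|m|})$, and by \eqref{thin} it never vanishes. Every solution
of $(\Delta+q)z=0$ in $\overline{Q_0}$ satisfies
\begin{equation}\label{E}
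z(c,\cdot)-\cK_0z(c',\cdot)=E\,z_x(x_3,\cdot).
\end{equation}
For these values of $p$ and $\eta$ we also have $b=E\delta_{y_0}$.

We turn to the strip $-a\leq x\leq c$, and introduce the weight
\[
w(x)=\sigma+\max\{a-|x|,0\}.
\]
Let $\cA$ be the space of functions $f=\sum f_m(x)e_m(y)$, with continuous
$f_m$, such that $\sum_m\sup_x\rme^{|m|w}|f_m|<\infty$. It is a Banach
algebra, because $\rme^{|m|w(x)}$ is submultiplicative in $m$. Let
$\cB\subset\cA$ be defined by the norm $\sum_m\|f_m\|_m$, where
\[
\|f_m\|_m=\sup_x\rme^{|m|w}|f_m|+\jm\sup_{|x|\leq a}\rme^{|m|w}|f_m| .
\]
Let $\cX$ be the Banach space of those $v$ whose derivatives of order at most
two belong to $\cA$ and such that $\Delta v\in\cB$. Its elements are of class
$C^2$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[c'-a,\infty)$. Let $\varphi=(\varphi_m)_{m\in\mathbb{Z}}$ be a sequence,
real in Model I and complex in Model II, with small norm
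$\sum\jm^2\rme^{(\sigma+a)|m|}|\varphi_m|$. Set
\[
\Phi(x,y)=x+\rmi y+\sum_m\varphi_m\,\chi\big(\jm(x-a)\big)\,
\rme^{m(x+\rmi y)} .
\]
The derivatives of $\Phi-\mathrm{id}$ of order at most two are bounded, in the
norm of $\cA$, by $C\|\varphi\|$. (In Model I we use the same norm for the odd
functions that occur as components or derivatives.) Thus $\Phi$ is a
diffeomorphism onto its image. It is conformal for $|x|\leq a$ and it is the
identity for $x\geq c'$. In Model I it preserves the lines $y=0,\pi$. The
curves $\Gamma_j=\Phi(\{x=x_j\})$, $j=1,2$, are analytic graphs, and $\Phi$
conjugates $x\mapsto-x$ to the Schwarz reflection in $\Gamma_2$.

Put $J=\det D\Phi$ and $\mathsf{A}=J\,D\Phi^{-1}D\Phi^{-T}$. Then
$u=v\circ\Phi^{-1}$ solves \eqref{eq} if and only if
\[
\mathcal{L}v:=\dive(\mathsf{A}\nabla v)
+\mathsf{A}\nabla(\log\rho\circ\Phi)\cdot\nabla v+J\,(q\circ\Phi)\,v=0 .
\]
The term $\dive((\mathsf{A}-I)\nabla v)$ belongs to $\cA$ and vanishes for
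$|x|\leq a$. The two lower order terms belong to $\cA$ together with their
$y$-derivatives. So $\mathcal{L}v\in\cB$ for $v\in\cX$. With two further real
unknowns $t$ and $\lambda$, we define
\begin{multline}\label{F}
\cF(v,\varphi,p,t,\lambda)=\big(\mathcal{L}v,\ \ v_x(-a,\cdot),\ \
v_x(0,\cdot)-\rmi tv(0,\cdot),\\
v(c,\cdot)-\cK v(c',\cdot)-\lambda b\big)
\in\cB\times Y^1_\sigma\times Y^1_{\sigma+a}\times Y^2_\sigma .
\end{multline}
All spaces are regarded as real Banach spaces. The coefficients of
$\mathcal{L}$ are given by convergent power series in Banach algebras. Hence
$\cF$ is $C^1$ near $(u_0,0,0,0,0)$, and both $\cF$ and its derivative are
jointly continuous in the unknowns and in $(\eta,y_0)$. For $\eta=0$ it
vanishes at this point.

Let $T$ be the derivative there, for $\eta=0$ and $y_0=1$. We denote
increments by the same letters as the unknowns, and we write the increment of
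$v$ as $z+\nabla u_0\cdot\dot\Phi$, where $\dot\Phi=\Phi-\mathrm{id}$. The
last term belongs to $\cX$, because $\dot\Phi$ is harmonic for $|x|\leq a$.
Let $h_j=\Re\dot\Phi(x_j,\cdot)$, $j=1,2$, and
\[
B_jh=\partial_yu_0(x_j,\cdot)\,h'-\partial_x^2u_0(x_j,\cdot)\,h,
\qquad j=1,2,3 .
\]
Three facts determine $T$. First, $\mathcal{L}(u_0\circ\Phi)=0$ for every
$\varphi$. Second, by the Cauchy--Riemann equations,
$\partial_x(\nabla u_0\cdot\dot\Phi)=-B_jh_j$ on $x=x_j$. Third, the
linearization of the condition $u_x-p'u_y=0$ on $x=x_3+p(y)$ is
$\dot u_x=B_3p$. Therefore
\begin{multline}\label{T}
T(z,\varphi,p,t,\lambda)=\big((\Delta+q)z,\ \ z_x(x_1,\cdot)-B_1h_1,\\
z_x(0,\cdot)-B_2h_2-\rmi tu_0(0,\cdot),\ \
z(c,\cdot)-\cK_0z(c',\cdot)-E(B_3p+\lambda\delta_1)\big).
\end{multline}
The coefficient of $\rme^{\rmi my}$ in $2h_j$ is
$\varphi_m\rme^{mx_j}+\overline{\varphi_{-m}}\rme^{-mx_j}$. Solving these two
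equations for $m>0$, we see that $\varphi\mapsto(h_1,h_2)$ has kernel of
dimension at most one. Its range consists of all real pairs in
$Y^2_\sigma\times Y^2_{\sigma+a}$ with equal means.

The next lemma replaces the reflection principle. It says that a solution on
the strip has a normal derivative on the middle mirror which belongs to
$Y^1_{\sigma+a}$, and that the first mirror acts on this derivative with
exactly the corresponding strength.

\begin{lem}\label{reflem}
The operator
$T_0z=\big((\Delta+q)z,\ z_x(x_1,\cdot),\ z(c,\cdot)-\cK_0z(c',\cdot)\big)$
is Fredholm from $\cX$ to $\cB\times Y^1_\sigma\times Y^2_\sigma$, and it is
invertible on the modes with $|m|$ large. On these modes, if
$T_0z=(0,e_m,0)$, then $z_x(0,\cdot)=l_me_m$ with $l_m$ real and
$\rme^{a|m|}l_m\to1$.
\end{lem}

\begin{proof}
The operator acts on each mode separately. Let $m\neq0$ and let
$z''-m^2z=f$, $z'(-a)=g$, $z(c)=\tilde g$. We claim that
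\begin{equation}\label{modest}
\sup_x\rme^{|m|w}\big(m^2|z|+|mz'|+|z''|\big)\leq
C\big(\|f\|_m+\rme^{\sigma|m|}(|mg|+m^2|\tilde g|)\big).
\end{equation}
The Green function of this problem is bounded by
$\rme^{-|m||x-s|}/|m|$, and its $x$-derivative by $2\rme^{-|m||x-s|}$.

For $|s|\leq a$ we use $w(x)-|x-s|\leq w(s)$. This gains one power of $|m|$,
and the other is provided by the norm $\|f\|_m$. For $s>a$ we have
$w(s)=\sigma$ and
\[
\rme^{|m|(w(x)-\sigma)}\int_a^c\rme^{-|m||x-s|}\,ds\leq2/|m| ,
\]
which gains both powers. For the boundary terms we use
$w(x)-\sigma\leq\min\{x+a,c-x\}$. The equation then bounds $z''$, and
\eqref{modest} follows.

Now $\|qz\|_m$ is at most $C/|m|$ times the left-hand side of \eqref{modest},
and the multiplier of $\cK_0$ tends to zero. A Neumann series and a summation
over $m$ give the invertibility on high modes. Each of the finitely many
remaining modes is a boundary value problem for an ordinary differential
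equation, hence is Fredholm.

Finally, if $T_0z=(0,e_m,0)$, then by \eqref{E} the function $z$ extends to a
solution with $z_x(x_3,\cdot)=0$. By the Volterra equation for this solution,
$z_x$ is proportional to $\sinh(|m|(x_3-x))(1+O(1/|m|))$ for $-a\leq x\leq0$.
\end{proof}

For later use we record the operators $B_j$. In Model I, with $s_j=\cos x_j$,
that is $(s_1,s_2,s_3)=(-1,1,1)$, and with $e_{-m}=e_m$,
\begin{equation}\label{BI}
2B_je_m=(4+m)e_{m-1}+(4-m)e_{m+1}
+\rmi s_j\big[(1+2m)e_{m-2}+(1-2m)e_{m+2}\big].
\end{equation}
In Model II,
\begin{equation}\label{BII}
B_je_m=(r_j^2-1-m)\,\cC_j\,e_{m+1}.
\end{equation}

\begin{lem}\label{fredlem}
The operator $T$ is Fredholm, for every choice of $\cP$.
\end{lem}

\begin{proof}
The variables $p,t,\lambda$ are finite dimensional, and Lemma~\ref{reflem}
eliminates $z$. So it suffices to prove that
\[
(h_1,h_2)\mapsto l\,B_1h_1-B_2h_2
\]
is Fredholm from the real pairs in $Y^2_\sigma\times Y^2_{\sigma+a}$ to
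$Y^1_{\sigma+a}$. Here $l$ is the multiplier $l_m$, set to zero on the low
modes. We multiply the coefficients of $h_1$, of $h_2$ and of the image by
$\jm^2\rme^{\sigma|m|}$, $\jm^2\rme^{(\sigma+a)|m|}$ and
$\jm\rme^{(\sigma+a)|m|}$ respectively, so that all spaces become $\ell^1$.

In Model I we separate the real and imaginary parts of the image. By
\eqref{BI} we get a banded operator on $\ell^1(\mathbb{N},\R^2)$ whose
diagonals converge. Up to a compact operator, it is the block Toeplitz
operator with symbol
\[
\begin{pmatrix}
\frac12(\zeta^{-1}-\zeta) & -\frac12(\xi^{-1}-\xi)\\[2pt]
-(\zeta^{-2}-\zeta^2) & -(\xi^{-2}-\xi^2)
\end{pmatrix},\qquad |\zeta|=\rme^\sigma,\quad\xi=\rme^\pi\zeta .
\]
The determinant equals
\[
-\tfrac12(\zeta^{-1}-\zeta)(\xi^{-1}-\xi)
\big[(1+\rme^\pi)\zeta+(1+\rme^{-\pi})\zeta^{-1}\big],
\]
and it does not vanish, since $\sigma>0$. The inverse symbol has
exponentially decaying coefficients, and its Toeplitz operator is an inverse
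modulo compact operators.

In Model II, for $m>0$, the $m$-th coefficients of $h_1,h_2$ determine the
coefficient $1+m$ of the image and the conjugate of the coefficient $1-m$.
They do so through a $2\times2$ matrix. By \eqref{BII}, up to fixed nonzero
factors in the rows, this matrix converges to
\[
\begin{pmatrix}-\rme^{-a}\cC_1&\cC_2\\ \rme^{a}\cC_1&-\cC_2\end{pmatrix},
\]
which is invertible.
\end{proof}

\begin{prop}\label{ontoprop}
One can choose $x_3$ in Model I, and $r_1$ in Model II, and then $\cP$, in
such a way that $T$ is onto.
\end{prop}

\begin{proof}
For $\cP=\{0\}$ the range of $T$ is closed and has finite codimension. So it
is enough to show that a continuous real linear functional $\Lambda$ is zero
if it annihilates \eqref{T} for all $z,\varphi,t,\lambda$ and all real
$p\in C_c^\infty(2,3)$. Define
$\gamma^m=(\gamma^m_1,\gamma^m_2,\gamma^m_3)\in\mathbb{C}^3$ by
\[
\Lambda(0,g_1e_m,g_2e_m,g_3Ee_m)=\Re\sum_j\gamma_j^mg_j,
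\qquad g_j\in\mathbb{C}.
\]
By \eqref{E},
\begin{equation}\label{rel}
\sum_j\gamma^m_jz'(x_j)=0\quad\text{whenever }z''=(m^2-q)z .
\end{equation}
The equation $z''-(m^2-q)z=f$ is solvable for every continuous $f$, and
finite sums of modes are dense. Hence $\Lambda=0$ as soon as all $\gamma^m$
vanish.

The numbers $\gamma^m_3$ decay exponentially, because $\sigma<x_3-c$. Thus
$p\mapsto\Lambda(0,0,0,EB_3p)$ is integration against a real analytic
function. This function vanishes on $(2,3)$, hence everywhere. Consequently
\begin{equation}\label{wall}
\Re\sum_m\gamma_j^m(B_jh)_m=0
\end{equation}
for every real trigonometric polynomial $h$ if $j=3$, and for those of zero
mean if $j=1,2$. For $h=1$, the sum of the left-hand sides with $j=1$ and
$j=2$ is zero.

\medskip\noindent
\emph{Model I.} Write $\gamma=\alpha-\rmi\beta$. By \eqref{BI}, condition
\eqref{wall} reads
\begin{equation}\label{rec}
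(4+m)\alpha_j^{|m-1|}+(4-m)\alpha_j^{m+1}
+s_j\big[(1+2m)\beta_j^{|m-2|}+(1-2m)\beta_j^{m+2}\big]=0 .
\end{equation}
It holds for all $j$ when $m\geq1$, and for $j=3$ when $m=0$. Relation
\eqref{rel} holds for $\alpha$ and $\beta$ separately. It gives
\[
\sum_j\gamma^1_j=0,\qquad\sum_js_j\gamma^2_j=0,\qquad
\gamma^m=(-l_m,1,-\tilde l_m)\,\gamma^m_2\quad(m\geq3),
\]
where $\kappa_m=\sqrt{m^2-5}$ and
\[
l_m=\frac{\sinh\kappa_mx_3}{\sinh\kappa_m(x_3+\pi)},\qquad
\tilde l_m=\frac{\sinh\kappa_m\pi}{\sinh\kappa_m(x_3+\pi)} .
\]
Since $\sin(\sqrt5\pi)\neq0$, it also shows that $\beta^0_3=0$ implies
$\beta^0=0$. For $m\geq3$, both $l_m\rme^{\pi\kappa_m}$ and
$\tilde l_m\rme^{x_3\kappa_m}$ lie in $[\frac12,1]$. Moreover
$l_m+\tilde l_m<1$ and $1\leq\kappa_{m+1}-\kappa_m\leq2$.

By the continuity of $\Lambda$, the quantities
\[
S_\alpha=\sup_{m\geq4}\rme^{-2\pi m}|\alpha_2^m|,\qquad
S_\beta=\sup_{m\geq3}\rme^{-2\pi m}|\beta_2^m|
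\]
are finite. Let $m\geq5$; the next constants are absolute. Dividing
\eqref{rec} for $j=3$ by $(1+2m)\tilde l_{m-2}$ we obtain
\[
|\beta_2^{m-2}|\leq C\rme^{-x_3}
\big(|\alpha_2^{m-1}|+|\alpha_2^{m+1}|+|\beta_2^{m+2}|\big).
\]
Eliminating $\alpha_2^{m+1}$ between the equations for $j=1$ and $j=2$ we
obtain
\[
(l_{m-1}-l_{m+1})|\alpha_2^{m-1}|\leq
Cl_{m-2}\big(|\beta_2^{m-2}|+|\beta_2^{m+2}|\big).
\]
Hence $S_\beta\leq C\rme^{-x_3}(S_\alpha+S_\beta)$ and
$S_\alpha\leq CS_\beta$. We fix $x_3$ so large that this forces
$S_\alpha=S_\beta=0$.

It remains to use \eqref{rec} for $m\leq4$.
\begin{itemize}
\item For $m=4$ we get $8\alpha_j^3+9s_j\beta_j^2=0$. Summing over $j$ gives
$(1-l_3-\tilde l_3)\alpha_2^3=0$, so $\alpha^3=\beta^2=0$.
\item For $m=0$ we get $\alpha^1_3=0$.
\item For $m=2$ we get $6\alpha_j^1+5s_j\beta_j^0=0$. So $\beta^0_3=0$, and
then $\beta^0=\alpha^1=0$.
\item For $m=3$ we get $\alpha^2_j=-s_j\beta^1_j$, and then $m=1$ gives
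$\alpha^0=0$.
\end{itemize}
Since $\rmi u_0(0,\cdot)=\rmi e_1-e_2$, the variable $t$ yields
$\beta^1_2-\alpha^2_2=2\beta_2^1=0$. The variable $\lambda$ yields
$\alpha_3^2\cos2=0$, so $\beta^1_3=0$. From $\sum_j\beta^1_j=0$ we conclude
that $\beta^1=\alpha^2=0$.

\medskip\noindent
\emph{Model II.} For $n\in\mathbb{Z}$, using Bessel functions of order $|n|$,
put
\begin{align*}
W^n_{ij}&=r_ir_j\big(J_n'(r_i)Y_n'(r_j)-J_n'(r_j)Y_n'(r_i)\big)\\
&=r_ir_j\mu_n(r_i)\mu_n(r_j)\sin\big(\theta_n(r_j)-\theta_n(r_i)\big),
\end{align*}
and $V^n=(W^n_{23},W^n_{31},W^n_{12})$. If $W^n_{12}\neq0$, then \eqref{rel}
says that $\gamma^n$ is a multiple of $V^n$. For $n=\pm1$, by the constancy
of the Wronskian, it says that $\sum_j\gamma_j^{n}/\cC_j=0$. By \eqref{BII},
condition \eqref{wall} gives
\begin{equation}\label{pair}
(r_j^2-1-m)\,\gamma_j^{1+m}+(r_j^2-1+m)\,\overline{\gamma_j^{1-m}}=0,
\qquad m\geq1,\ j=1,2,3.
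\end{equation}
It follows that $\gamma^n=0$ for all $n\neq1$, provided that
\begin{enumerate}
\item[(a)] $(r_3^2-n)W_{12}^n\neq0$ for $n\neq\pm1$;
\item[(b)] $R_{1+m}\neq R_{1-m}$ for $m\geq1$, $m\neq2$, where
$R_n=\dfrac{(r_1^2-n)W^n_{23}}{(r_3^2-n)W^n_{12}}$;
\item[(c)] $\Theta=\displaystyle\sum_j
\frac{(r_j^2-3)V_j^3}{(r_j^2+1)\,\cC_j}\neq0$.
\end{enumerate}
These are countably many conditions, and each is the non-vanishing of an
analytic function of $r_1\in(0,\infty)$. We check that none of these
functions is identically zero. Then all conditions hold for some arbitrarily
large $r_1$.

Fix $n\neq\pm1$. By \cite[\S10.18(iii)]{DLMF}, as $\tau=1/r\to0$,
\begin{align*}
\mu_n(r)&=\sqrt{2\tau/\pi}\,\Big(1-\frac{4n^2-3}{16}\tau^2+O(\tau^4)\Big),\\
\theta_n(r)-\theta_1(r)&=\text{const}+\frac{n^2-1}{2}
\Big(\tau+\frac{2n^2+25}{24}\tau^3+c_n\tau^5+O(\tau^7)\Big).
\end{align*}
Let $r_1\to\infty$ and $\tau_j=1/r_j$. The differences of the $\tau_j$ have
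exact order $r_1^{-2}$, and the differences of the $\theta_1(r_j)$ are
multiples of $\pi$. This gives (a) for large $r_1$.

In $R_n$, apart from factors independent of $n$ and errors $O(r_1^{-4})$, the
polynomial terms contribute $1-n(\tau_1^2-\tau_3^2)$. The moduli contribute
$1+\frac{n^2}{4}(\tau_1^2-\tau_3^2)$, and the sines contribute
$1+\frac{n^2}{12}(\tau_3-\tau_1)(\tau_1+\tau_2+\tau_3)$. Therefore
\[
R_n=R\,\Big(1+\big(\tfrac{n^2}{8}-n\big)(\tau_1^2-\tau_3^2)+O(r_1^{-4})\Big),
\]
with $R\neq0$ independent of $n$. The values of $n^2/8-n$ at $n=1\pm m$
differ by $3m/2$, and $\tau_1^2-\tau_3^2$ has exact order $r_1^{-3}$. This
gives (b) for large $r_1$.

For (c) let $r_1\to0$. Then $\cC\to J_1$, $\cC_1\sim r_1$, and $r_2<r_3$ tend
to two zeros of $J_1'$, still denoted by $r_2,r_3$. Both exceed $\sqrt3$. At
a zero of $J_1'$ the recurrence relations give $rJ_3'=4(r^2-3)J_1/r^2$. Since
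$r_1Y_3'(r_1)$ has exact order $r_1^{-3}$, the term $j=1$ is negligible, and
\[
\frac{\Theta}{r_1Y_3'(r_1)}\to
\frac{4(r_2^2-3)(r_3^2-3)
\big[(1+r_3^{-2})J_1(r_3)^2-(1+r_2^{-2})J_1(r_2)^2\big]}
{(r_2^2+1)(r_3^2+1)J_1(r_2)J_1(r_3)} .
\]
The bracket is negative, because $J_1^2+r^2J_1'^2/(r^2-1)$ decreases for
$r>1$. This proves (c), and we fix $r_1$.

Only $\gamma^1$ is left. From \eqref{wall} with $h=1$ we get
\[
\Re\gamma_3^1=0,\qquad\sum_{j=1,2}(r_j^2-1)\,\cC_j\,\Re\gamma^1_j=0 .
\]
The function $(r^2-1)\cC^2+r^2\cC'^2$ has derivative $2r\cC^2$, so
$(r_1^2-1)\cC_1^2\neq(r_2^2-1)\cC_2^2$. Together with
$\sum_j\gamma^1_j/\cC_j=0$ this gives $\Re\gamma^1=0$. The variable $t$
yields $\Im\gamma^1_2=0$, and the variable $\lambda$ yields
$\Im\gamma_3^1\sin1=0$. Hence $\gamma^1=0$.
\end{proof}

We restrict $\cF$ to a complement of the finite dimensional kernel of $T$ and
apply the implicit function theorem with parameters. This gives the following
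result.

\begin{prop}\label{iftprop}
Let $\mathcal{U}$ be a neighborhood of $(u_0,0,0,0,0)$. There is $\delta>0$
such that, whenever $0\leq\eta<\delta$ and $|y_0-1|<\delta$, there is a
continuous map $\Psi:\{\|g\|_{Y^2_\sigma}\leq\delta\}\to\mathcal{U}$ with
$\cF(\Psi(g))=(0,0,0,g)$.
\end{prop}

\section{The slit and the proof of Theorem~\ref{cellthm}}\label{slitsec}

We fix a small bounded $\mathcal{U}$, the corresponding $\delta$, and a small
$\eta\in(0,\delta)$. From now on, sets in the variables $(x,y)$ are identified
with the symmetric subsets of $\R^N$ that they describe, and all functions are
symmetric.

Let $D_*$ be the following solid block. In Model I it is
$\{x\leq L,\ -1\leq y\leq\pi+1\}$, extending on the left up to the axis if
$N\geq3$, and up to $x=-2\pi$ if $N=2$. In Model II its section is the disc
$|Z|\leq r_2\rme^L$. Let $U$ be the total field of $D_*$. By uniqueness for
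the Cauchy problem, $U$ cannot vanish on an open part of $\partial D_*$. So we
can fix $y_0$ with
\[
|y_0-1|<\delta,\qquad U(L,y_0)\neq0 .
\]
We join $Q_p$ to the exterior by the slit
$\Sigma_\varepsilon=\{x_3\leq x\leq L,\ |y-y_0|<\varepsilon\}$, and set
\[
O_\varepsilon=Q_p\cup\Sigma_\varepsilon\cup(\R^N\backslash D_*).
\]
In $O_\varepsilon$ we consider the scattering problem with incident wave
$A\rme^{\rmi X_N}$, Dirichlet datum $g$ on $x=c'$, and the homogeneous Neumann
condition on the rest of the boundary. It is uniquely solvable, by Rellich's
lemma, unique continuation and the Fredholm alternative. We write the trace of
its solution $u_\varepsilon$ on $x=c$ as $\cK_\varepsilon g+Ab_\varepsilon$.
By the pull-back used for $\cK$, both $\cK_\varepsilon$ and $b_\varepsilon$
are continuous in $p$.

\begin{lem}\label{slitlem}
There is a constant $d\neq0$ such that, as $\varepsilon\to0$,
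\[
\|\cK_\varepsilon-\cK\|_{Y^2_\sigma\to Y^2_{2\sigma}}\to0,\qquad
\Big\|\frac{b_\varepsilon}{2\varepsilon d}-b\Big\|_{Y^2_{2\sigma}}\to0,
\]
uniformly for $p$ in a small closed ball of $\cP$.
\end{lem}

\begin{proof}
We truncate $O_\varepsilon$ by a large sphere. There we use the outgoing
Dirichlet-to-Neumann map, whose real part is nonpositive. Let
$\mathfrak{a}_\varepsilon$ be the resulting sesquilinear form on the $H^1$
functions vanishing on $x=c'$. We first show that, for small $\varepsilon$,
\begin{equation}\label{apriori}
\|z\|_{H^1}\leq C\sup_{\|\psi\|_{H^1}=1}|\mathfrak{a}_\varepsilon(z,\psi)|,
\end{equation}
with $C$ independent of $\varepsilon$ and $p$.

Otherwise there are sequences with $\varepsilon\to0$, $p$ convergent and
$\|z\|_{H^1}=1$, along which the supremum tends to zero. Pass to weak limits
in $Q_p$ and outside $D_*$. Test functions vanishing near the limiting
positions of the two mouths of the slit are dense in each of these regions,
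because points of the plane have zero capacity. Hence the limits solve the two
uncoupled homogeneous problems, and so they vanish. By compactness, $z\to0$ in
$L^2$ of both regions and in $L^2$ of the inner mouth.

On each segment $y=\text{const}$ of the slit we have
\[
\|z\|_{L^2}\leq(L-x_3)^{1/2}|z(x_3,y)|+\tfrac2\pi(L-x_3)\|z_x\|_{L^2}.
\]
Since $\rho$ is close to $1$, condition \eqref{thin} gives
$\int_{\Sigma_\varepsilon}\rho q|z|^2\leq
\frac12\int_{\Sigma_\varepsilon}\rho|\nabla z|^2+o(1)$.
Now $\Re\,\mathfrak{a}_\varepsilon(z,z)\to0$ implies $\|z\|_{H^1}\to0$. This
contradiction proves \eqref{apriori}.

Let $\tilde u$ be equal to $AU$ outside $D_*$, equal in $Q_p$ to the solution
which defines $\cK g$, and let it interpolate linearly in $x$ between these
two functions in the slit. Both are smooth up to the boundary near the mouths.
So $\tilde u$ and $\nabla\tilde u$ are $O(\|g\|_{Y^2_\sigma}+|A|)$ in the
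slit, and the slit is the only region where $\tilde u$ leaves a residual in
the weak formulation. By \eqref{apriori},
\begin{equation}\label{half}
\|u_\varepsilon-\tilde u\|_{H^1}
+\|u_\varepsilon\|_{H^1(\Sigma_\varepsilon)}
\leq C\varepsilon^{1/2}\big(\|g\|_{Y^2_\sigma}+|A|\big).
\end{equation}
With $A=0$, this and \eqref{analytic} prove the first assertion.

Let now $g=0$ and $A=1$, and let $M_\varepsilon(x)$ be the mean of
$u_\varepsilon$ over the cross-section of the slit. By \eqref{half},
$M_\varepsilon$ is bounded in $H^1(x_3,L)$. Traces of planar $H^1$ functions
on lines belong to $L^4$. Hence the means of $u_\varepsilon-\tilde u$ over the
two mouths are $O(\varepsilon^{1/4})$. Testing the equation with functions of
$x$ alone, we find that every weak limit $M$ of $M_\varepsilon$ satisfies
\[
(\rho M')'+\rho qM=0,\qquad M(x_3)=0,\qquad M(L)=U(L,y_0),
\]
with $\rho=\rho(x,y_0)$. By \eqref{thin} this determines $M$, independently of
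$p$. Since $M\not\equiv0$, the number $d=\rho(P)M'(x_3)$ is not zero.

For $\xi\in S$, Green's formula gives
\[
u_\varepsilon(\xi)=-\int_{\Sigma_\varepsilon}
\rho\,(\nabla u_\varepsilon\cdot\nabla\psi-qu_\varepsilon\psi)\,dx\,dy,
\]
where $\psi$ is any Lipschitz function equal to $\mathcal{G}(\xi,\cdot)$ on
the inner mouth and to zero on the outer one. We choose
\[
\psi=\mathcal{G}(\xi,P)\frac{L-x}{L-x_3}
+\big(\mathcal{G}(\xi,(x_3,y))-\mathcal{G}(\xi,P)\big)
\max\Big\{1-\frac{x-x_3}{\varepsilon},0\Big\}.
\]
The second term has $H^1$ norm $O(\varepsilon)$, so by \eqref{half} it
contributes $O(\varepsilon^{3/2})$. The first contributes
$2\varepsilon\,(d+o(1))\,\mathcal{G}(\xi,P)$, as one sees by passing to the
limit $M$ and integrating by parts. Both estimates are uniform in $\xi$ and
$p$, and \eqref{analytic} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cellthm}]
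For $(v,\varphi,p,t,\lambda)\in\mathcal{U}$ put
\[
\mathcal{E}(v,\varphi,p,t,\lambda)=(\cK_\varepsilon-\cK)v(c',\cdot)
+\lambda\Big(\frac{b_\varepsilon}{2\varepsilon d}-b\Big).
\]
By Lemma~\ref{slitlem} we can fix $\varepsilon$ so small that
$\|\mathcal{E}\|_{Y^2_{2\sigma}}\leq\delta/2$ on $\mathcal{U}$.

In Model II we also round off smoothly the four corners of the slit, within a
distance $\varepsilon'\ll\varepsilon$. As $\varepsilon'\to0$, the rounded
domains satisfy a uniform cone condition, so they have uniformly bounded $H^1$
extension operators \cite{Che}. They differ from $O_\varepsilon$ by sets whose
measure tends to zero. Hence weak limits of bounded solutions solve the
problem in $O_\varepsilon$, and the convergence is strong in $L^2$ on bounded
sets. By uniqueness in $O_\varepsilon$ and the usual normalization argument,
the solutions are indeed bounded, and they converge in $L^2(S)$, uniformly in
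$p$ and for bounded data. So, for small $\varepsilon'$, we may replace
$O_\varepsilon$ by the rounded domain, keep the same notation, and still have
$\|\mathcal{E}\|_{Y^2_{2\sigma}}\leq\delta$.

The embedding $Y^2_{2\sigma}\subset Y^2_\sigma$ is compact. Therefore
$\mathcal{E}\circ\Psi$ is a continuous compact map of the closed ball of
radius $\delta$ in $Y^2_\sigma$ into itself. By Schauder's theorem it has a
fixed point $g$. Let $(v,\varphi,p,t,\lambda)=\Psi(g)$ and
$A=\lambda/(2\varepsilon d)$. By \eqref{F},
\begin{gather*}
\mathcal{L}v=0,\qquad v_x(-a,\cdot)=0,\qquad v_x(0,\cdot)=\rmi tv(0,\cdot),\\
v(c,\cdot)=\cK_\varepsilon v(c',\cdot)+Ab_\varepsilon .
\end{gather*}

We claim that $t=0$. Multiply the first equation by
$(\rho\circ\Phi)\overline v$, integrate over $-a<x<0$, and take imaginary
parts. We obtain $t\int(\rho\circ\Phi)|v|^2\,dy=0$ on $x=0$. Since $v$ is
close to $u_0$, the claim follows. As $\Phi$ is conformal for $|x|\leq a$, the
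function $v\circ\Phi^{-1}$ has zero normal derivative on both $\Gamma_1$ and
$\Gamma_2$.

Let $u_\varepsilon$ be the solution in $O_\varepsilon$ with data $v(c',\cdot)$
and $A$. It agrees with $v$ on $x=c'$ and on $x=c$. By \eqref{thin} it agrees
with $v$ between these lines, where $\Phi$ is the identity. Hence
$v\circ\Phi^{-1}$ and $u_\varepsilon$ define a single solution $\hat u$ of the
Helmholtz equation in the connected open set
\[
G=\Phi(\{-a<x<c\})\cup O_\varepsilon .
\]
It has zero normal derivative on $\partial G$, and $\hat u-A\rme^{\rmi X_N}$
satisfies the radiation condition.

The set $D=\R^N\backslash G$ is an obstacle. In Model I it is of type (I). In
Model II it is of type (II): its section consists of the region enclosed by
$\Gamma_1$ and of the ring $x_3+p(y)\leq x\leq L$, cut open by the rounded
slit.

Finally, $A\neq0$. Otherwise $\hat u$ would be a nontrivial radiating solution
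of the homogeneous Neumann problem in $G$, against Rellich's lemma and unique
continuation. Thus $u=\hat u/A$ is the solution of \eqref{dirpbm}, and
$\Omega=\Phi(\{-a<x<0\})$ is a hidden cell of the required form.
\end{proof}

\end{document}
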